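\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\epsilon}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\dive}{\mathrm{div}\,}
\newcommand{\ins}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{claim}{Claim}[section]
\numberwithin{equation}{section}

\begin{document}
\title{Concentration of solutions along submanifolds for a class of fractional elliptic equations in $\R^N$ via inner variations}
\author{Claude}
\date{Autonomous unpublished manuscript}
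\maketitle

\begin{abstract}
We prove the fractional version of the Ambrosetti--Malchiodi--Ni conjecture for
$$
\e^{2s}(-\Delta)^s u+V(x)u=u^p \quad \mbox{in } \R^N,
$$
for every $s\in(0,1)$ and in every dimension and codimension. Let $1\le k\le N-1$, let $p>1$ be subcritical in dimension $N-k$, and let $K$ be a closed $k$-dimensional submanifold which is a nondegenerate critical point of $\int_K V^{\frac{p+1}{p-1}-\frac{N-k}{2s}}$. Then there are positive solutions concentrating along $K$ for all small $\e$ outside a set whose measure in $(0,t)$ is $O(t^l)$ for every $l$. No symmetry is assumed. Criticality of $K$ is necessary, and no value of $\e$ is excluded when $K$ is an orbit of a symmetry group of $V$.
\end{abstract}

\section{Introduction}

Consider the fractional nonlinear Schr\"odinger equation
$$
i\e\frac{\partial\Psi}{\partial t}=\e^{2s}(-\Delta)^s\Psi+(V(x)+E)\Psi-|\Psi|^{p-1}\Psi,\quad x\in\R^N, \eqno{(NLS)}
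$$
with $N\ge2$, $s\in(0,1)$, $p>1$ and $E\in\R$. The function $\Psi=e^{-iEt/\e}u(x)$, with $u>0$, is a standing wave when
$$
\left\{\begin{array}{l}
\e^{2s}(-\Delta)^su+V(x)u=u^p\quad\mbox{in }\R^N,\\
u\in H^{2s}(\R^N)\cap L^\infty(\R^N),\quad u>0 .
\end{array}\right. \eqno{(P_\e)}
$$
The basic question of the semiclassical theory is on which sets such solutions can concentrate as $\e\to0$.

For $s=1$, concentration at points goes back to Floer and Weinstein \cite{FW}, Rabinowitz \cite{R}, and del Pino and Felmer \cite{DF}. Ambrosetti, Malchiodi and Ni \cite{AMN} found solutions concentrating on spheres when $V$ is radial. They conjectured that, along a sequence $\e_j\to0$, concentration occurs on any $k$-dimensional submanifold which is a nondegenerate critical point of a certain weighted volume. This was proved by del Pino, Kowalczyk and Wei \cite{DKW} for planar curves, by Mahmoudi, Malchiodi and Montenegro \cite{MMM} for curves in $\R^N$, by Wang, Wei and Yang \cite{WWY} for hypersurfaces, and by Mahmoudi, Subiabre S\'anchez and Yao \cite{MSY} in general. Some values of $\e$ are excluded in these works, because eigenvalues of the linearized operator keep crossing zero as $\e\to0$.

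For $s\in(0,1)$, Alves and Miyagaki \cite{AM} adapted the penalization method of \cite{DF} and obtained solutions concentrating at minimum points of $V$. Solutions with one or several peaks were also found in \cite{CZ,DDW,Seok,CG}. Their location is studied in \cite{FMV}, and their Morse index and local uniqueness in \cite{DFGX}. All these results concern concentration at points. D\'avila, del Pino and Wei \cite[end of Section 1]{DDW} raised the problem of higher dimensional concentration. To our knowledge it has remained open, even for spheres and radial potentials. Gluing along submanifolds has been carried out for other fractional equations: see \cite{CLW} for the Allen--Cahn equation with $s>1/2$, and \cite{ACD} for the singular Yamabe problem.

Here we solve this problem. Fix $1\le k\le N-1$, put $n=N-k$, and assume
$$
1<p<\frac{n+2s}{n-2s}\ \mbox{ if } n>2s,\qquad 1<p<\infty\ \mbox{ if } n\le 2s, \leqno{(p)}
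$$
$$
V\in C^\infty(\R^N)\mbox{ is bounded with all its derivatives, and } V_0=\inf V>0. \leqno{(V_0)}
$$
Note that $p$ may be supercritical in $\R^N$. By Frank and Lenzmann \cite{FL} and Frank, Lenzmann and Silvestre \cite[Proposition 3.1 and Theorem 3]{FLS}, the equation $(-\Delta)^sw+w=w^p$ in $\R^n$ has a smooth radial solution, the ground state, such that
\begin{equation}\label{FLS}
w\asymp(1+|z|)^{-n-2s},\qquad \ker_{L^2}\big((-\Delta)^s+1-pw^{p-1}\big)=\mathrm{span}\{\partial_1w,\dots,\partial_nw\}.
\end{equation}
For $\mu>0$ we set $w_\mu(z)=\mu^{1/(p-1)}w(\mu^{1/2s}z)$, and we regard $w_\mu$ also as a function of $|z|$.

Let $K\subset\R^N$ be a smooth compact embedded $k$-dimensional submanifold without boundary. For a small normal vector field $h$ on $K$, define
$$
K_h=\{y+h(y):y\in K\},\qquad \cM(h)=\int_{K_h}V^\theta,\qquad \theta=\frac{p+1}{p-1}-\frac{n}{2s}.
$$
The Jacobi operator $\cJ$ is given by $\cM''(0)[h_1,h_2]=\int_K\cJ h_1\cdot h_2$. It is a self-adjoint elliptic operator of second order on the normal bundle. Our geometric conditions are
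$$
\cM'(0)=0,\ \mbox{ that is, the mean curvature vector of $K$ equals } \theta(\nabla\log V)^\perp, \leqno{(V_1)}
$$
$$
\ker\cJ=\{0\}. \leqno{(V_2)}
$$

\begin{thm}\label{main}
Let $s\in(0,1)$ and $1\le k\le N-1$, and assume $(p)$ and $(V_0)$.

\noindent $i)$ Assume $(V_1)$ and $(V_2)$. There are $\e_0,\gamma>0$ and a set $\cR\subset(0,\e_0)$ with
$$
|\cR\cap(0,t)|=O(t^l)\quad\mbox{as } t\to0,\quad\mbox{for every } l,
$$
such that $(P_\e)$ has a solution $u_\e$ for every $\e\in(0,\e_0)\setminus\cR$. Moreover, there are normal fields $h_\e$, with $\|h_\e\|_{C^j}=O(\e^\gamma)$ for every $j$, such that, with $d_\e=\dist(\cdot,K_{h_\e})$,
\begin{equation}\label{profile}
\sup_{x\in\R^N}\big|u_\e(x)-w_{V(x)}(d_\e(x)/\e)\big|=O(\e^\gamma)
\end{equation}
and
\begin{equation}\label{twosided}
u_\e\asymp(1+d_\e/\e)^{-n-2s}(1+d_\e)^{-k}\quad\mbox{in }\R^N.
\end{equation}

\noindent $ii)$ Suppose that $V$ is invariant under a closed group $\mathcal G\subset O(N)$ and that $K$ is an orbit of $\mathcal G$. Assume $(V_1)$, and that $\ker\cJ$ contains no nonzero $\mathcal G$-equivariant field. Then the conclusion of $i)$ holds with $\cR=\emptyset$.

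\noindent $iii)$ Conversely, suppose that along a sequence $\e\to0$ there are solutions $u_\e$ of $(P_\e)$ and smooth normal fields $h_\e\to0$ in $C^2$ for which the left side of \eqref{profile} tends to zero. Then $(V_1)$ holds.
\end{thm}

For radial $V$, part $ii)$ gives solutions concentrating on the sphere $\{|x|=r_0\}$, for all small $\e$, whenever $r_0>0$ is a nondegenerate critical point of $r^{N-1}V(r)^\theta$. If $s\ge1/2$, every $p>1$ is allowed. Part $i)$ shows that every closed submanifold $K$ is a concentration set for some potential. Indeed, let $\pi$ be the nearest point projection onto $K$ and $\mathbf H$ the mean curvature vector, and take $\theta\log V=\mathbf H(\pi x)\cdot(x-\pi x)+C|x-\pi x|^2$ near $K$. Then $(V_1)$ holds, and $\cJ$ is positive for large $C$. We do not know whether the set $\cR$ can be removed in $i)$.

The proofs for $s=1$ expand the equation to high order in Fermi coordinates. That scheme meets two obstacles here. Each order of the expansion brings a new power of the normal variable, which the algebraic decay of $w$ cannot absorb: if $n=1$ and $s\le1/4$, even $\int|z|^2w^2$ diverges. Also, distant parts of $K$ interact at a finite order in $\e$. We make no such expansion. We take as unknowns a function and a deformation of $\R^N$. In these variables the normalized energy has a limit with a nondegenerate critical point (Lemmas \ref{limit} and \ref{freeze}). This leading order information gains only a small power of $\e$, but the gain can be repeated indefinitely (Lemma \ref{step} and Theorem \ref{approx}). The same iteration shows that eigenfunctions with very small eigenvalue must oscillate rapidly along $K$, and a virial identity then shows that their eigenvalues cross zero with positive speed (Lemmas \ref{osc} and \ref{virial}).

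Several ingredients come from earlier work. The plan of combining very accurate approximate solutions with the variation of eigenvalues in $\e$ is that of Malchiodi and Montenegro \cite{MM}; see also \cite{MMP,PPS}, where the good parameters form a large set. Limits of second inner variations were computed by Le \cite{Le} for the Allen--Cahn energy. Measuring regularity by vector fields tangent to a submanifold is the classical idea of conormal regularity \cite[Section 18.2]{H}.

The operator $(-\Delta)^s$ is the Fourier multiplier with symbol $|\eta|^{2s}$. For $u\in H^s(\R^N)$ one has, see \cite{DPV},
$$
\int_{\R^N}|(-\Delta)^{s/2}u|^2=\frac{C(N,s)}2\iint\frac{(u(x)-u(x'))^2}{|x-x'|^{N+2s}}\,dx\,dx',\qquad
C(N,s)^{-1}=\int_{\R^N}\frac{1-\cos\zeta_1}{|\zeta|^{N+2s}}\,d\zeta .
$$

\noindent\textbf{Notation:}
\begin{itemize}
\item $A=\e^{2s}(-\Delta)^s$, $R=(A+V)^{-1}$, $S(u)=Au+Vu-u_+^p$, and $\la z\ra=1+|z|$.
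\item $\la f,g\ra=\e^{-n}\int_{\R^N}fg$ and $|f|_2=\la f,f\ra^{1/2}$. The supremum norm is $|f|_\infty$.
\item $c,C$ are positive constants independent of $\e$, and $f\asymp g$ means $cg\le f\le Cg$.
\item $x_\e\preceq\e^a$ means that $|x_\e|=O(\e^{a'})$ for every $a'<a$. Most objects below are families indexed by small $\e$, and we omit the index.
\item $\gamma\in(0,1)$ is an exponent which may decrease from line to line. It depends only on $N,k,s,p$ and on the parameters $\sigma,\tau$ introduced below, never on the families considered.
\end{itemize}

\section{The inner variation method}

Let $d=\dist(\cdot,K)$, and fix $d_0>0$ such that $\pi$ is smooth on the tube $\{d<2d_0\}$. For $y\in K$, let $P(y)$ be the orthogonal projection onto $T_yK$, let $\nu_y$ be the normal space, and let $\zeta^\perp=\zeta-P(y)\zeta$. In the tube we write
$$
x=y+\e z,\quad z\in\nu_y,\qquad \e^{-n}dx=j(y,\e z)\,dy\,dz,\quad j=1+O(\e|z|).
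$$
Fix $\beta:[0,\infty)\to[0,1]$, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$, all of whose positive powers are smooth. Put
$$
\chi=\beta(d/d_0),\qquad \beta_r=\beta\big(d/(\e r)\big),\qquad \sP=\chi\,P\circ\pi,\qquad f^\sharp(y,z)=(\chi f)(y+\e z),
$$
with $f^\sharp=0$ for $\e|z|\ge d_0$. The expected profile is
$$
\bar w(y,z)=w_{V(y)}(z),\qquad W(x)=\chi(x)\,w_{V(\pi x)}(d(x)/\e),
$$
and the expected size of the solution is
$$
\rho(x)=\e^{-k}\int_K\la (x-y)/\e\ra^{-N-2s}dy\asymp\la d/\e\ra^{-n-2s}\la d\ra^{-k}.
$$
We write $|f|_\rho=|f/\rho|_\infty$. Then $|f|_2+|f|_\infty\le C|f|_\rho$.

Let $s_0=\min\{s,1-s\}$, $\kappa(x)=\min\{|x|^{s_0-N},|x|^{-N-2s}\}$ and $\kappa_\e=\e^{-N}\kappa(\cdot/\e)$. We have $\kappa*\la\cdot\ra^{-N-2s}\le C\la\cdot\ra^{-N-2s}$ and $\int\la x\ra^s\kappa<\infty$. Hence
\begin{equation}\label{conv}
\kappa_\e*\rho\le C\rho,\qquad \big|\la d/\e\ra^t\,\kappa_\e*f\big|_2\le C\big|\la d/\e\ra^tf\big|_2\quad\mbox{for } |t|\le s .
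\end{equation}
The second inequality holds with the distance to any set in place of $d$. We fix $t_0=\min\{s,(p-1)(n+2s)\}$, so that $\rho^{p-1}\le C\la d/\e\ra^{-t_0}$.

Call a kernel $\mathcal K$ \emph{good} if $|x|^{|\alpha|}|\partial^\alpha\mathcal K(x)|\le C_\alpha\kappa(x)$ for all $\alpha$. The Bessel kernel $G_\mu$ of $((-\Delta)^s+\mu)^{-1}$ is good, and so is the kernel of $(-\Delta)^s(1-\Delta)^{-1}$. This follows by dyadic decomposition, since both symbols have order at most $-2s_0$ at infinity and, after subtracting a constant, have derivatives $O(|\eta|^{2s-|\alpha|})$ at the origin. Also $\int G_\mu=1/\mu$ and $G_\mu\ge c\la x\ra^{-N-2s}$, see \cite{FQT} and \cite[Section 2]{DDW}. The same facts hold in $\R^n$. With $M=\sup V$, the Neumann series gives
\begin{equation}\label{compare}
(A+M)^{-1}f\le Rf\le(A+V_0)^{-1}f\le C\kappa_\e*f\quad\mbox{for } f\ge0 .
\end{equation}

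\begin{lem}\label{decay}
For every $\alpha$, $|\partial^\alpha w(z)|\le C_\alpha\la z\ra^{-n-2s-|\alpha|}$.
\end{lem}

\begin{proof}
We have $w=G_1*w^p$. Consider the bound $\|f\|_{C^t(B_1(z))}\le C\la z\ra^{-n-2s}$. It passes from $w$ to $w^p$ by \eqref{FLS}. It passes from $f$ to $G_1*f$ with $t$ replaced by any noninteger $t'\le t+s$: use Schauder estimates for the part of $f$ near $z$, and differentiate the kernel for the rest. Therefore the estimate
$$
|\partial^\alpha w|\le C_\alpha\la z\ra^{-n-2s-\min\{|\alpha|,a\}}\quad\mbox{for all }\alpha
$$
holds with $a=0$. If it holds for some $a$, the chain rule gives $|\partial^\alpha w^p|\le C\la z\ra^{-p(n+2s)-\min\{|\alpha|,a\}}$. For $|z|=r\ge2$, split $w^p$ with the cutoff $\beta(2|\cdot|/r)$. Put the derivatives on $G_1$ in the inner part and on the function in the outer part. This gives the estimate with $a+(p-1)(n+2s)$ in place of $a$, and we iterate.
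\end{proof}

We now introduce families which vary along $K$ on scales no shorter than $\e^{1-\sigma}$, where $0<\sigma\le1$. Let $\mathcal D_\sigma$ consist of the operators
$$
\e\partial_i,\qquad \e^{1-\sigma}Z\cdot\nabla,\qquad\mbox{and, only when }\sigma=1,\quad\e\partial_\e .
$$
Here $Z$ is any vector field on $\R^N$, independent of $\e$, bounded with all its derivatives and tangent to $K$. The letter $\bD$ denotes a finite, possibly empty, product of these operators. A family $f$ of smooth functions (smooth also in $\e$ if $\sigma=1$) belongs to $\cS^a_\sigma$ if $|\bD f|_\rho\le C_{\bD}\e^a$ for every $\bD$. We put $\cS_\sigma=\bigcup_{a\in\R}\cS_\sigma^a$. A family $h$ of normal fields belongs to $\cS_\sigma(K)$ if there is $a\in\R$ with $\|h\|_{C^j}\le C_j\e^{a-j(1-\sigma)}$ for all $j$; when $\sigma=1$ we require this, with the same $a$, of every $(\e\partial_\e)^ih$. Elements of these classes are called \emph{slow}. Note that $\cS_1\subset\cS_\sigma$.

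For functions supported in $\{d\le d_0\}$, we get the same classes by using, in local coordinates $(y,z)$, the operators
\begin{equation}\label{fermi}
\partial_{z_j},\qquad\e^{1-\sigma}\partial_{y_i},\qquad\e^{1-\sigma}z_i\partial_{z_j},\qquad\mbox{and, when }\sigma=1,\quad \e\partial_\e\mbox{ at fixed }(y,z).
\end{equation}
Indeed, each system is a combination of the other, with coefficients which are smooth functions of $x$, possibly multiplied by $\e^\sigma$. By Lemma \ref{decay}, $W$ and $W^p$ belong to $\cS_1^0$. If $r=\e^{-\tau}$ with $0<\tau<1$, then every $\bD\beta_r$ is bounded.

The next lemma says that a slow family only has to be estimated without derivatives.

\begin{lem}\label{interp}
Let $f\in\cS_\sigma$ and $h\in\cS_\sigma(K)$.

\noindent $i)$ If $|f|\preceq\e^a$ for one of the norms $|\cdot|_2$, $|\cdot|_\infty$, $|\cdot|_\rho$, then $|\bD f|\preceq\e^a$ for that norm and every $\bD$.

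\noindent $ii)$ If $\|h\|_{H^j}\preceq\e^a$ for some $j\in\mathbb Z$, then $\|h\|_{H^{j+1}}\preceq\e^{a+\sigma-1}$.

\noindent $iii)$ Let $\sigma=1$. Then $|f|_2\preceq\e^a$ implies $|f|_\infty\preceq\e^a$, and $\|h\|_{H^1}\preceq\e^a$ implies $\|(\e\partial_\e)^ih\|_{C^j}\preceq\e^a$ for all $i,j$.
\end{lem}

\begin{proof}
For times in $[-1,0]$, the flow of $D\in\mathcal D_\sigma$ changes $\e$, $\rho$ and the Lebesgue measure by bounded factors. Taylor's formula along this flow gives
$$
|Df|\le C_{D,m}\sup_{\e/3\le\e'\le\e}\big(t^{-1}|f_{\e'}|+t^{m-1}|(D^mf)_{\e'}|\big),\qquad 0<t\le1 .
$$
Take for $t$ an arbitrarily small positive power of $\e$, and then take $m$ large. This gives $|Df|\preceq\e^a$, and $i)$ follows by induction. Part $ii)$ follows from $\|h\|_{H^{j+1}}\le C\|h\|_{H^j}^{1-1/m}\|h\|_{H^{j+m}}^{1/m}$ with $m$ large, and the derivatives $(\e\partial_\e)^ih$ are treated as in $i)$. For $iii)$, apply the Sobolev inequality on balls of fixed size, in the variables $(y,z)$ near $K$ and in the variable $x$ away from $K$.
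\end{proof}

To a normal field $h$ we associate
$$
X_h=\chi\,h\circ\pi,\qquad\Phi_h=\mathrm{id}+X_h,\qquad J_h=\det D\Phi_h .
$$
If $\|h\|_{C^1}$ is small, $\Phi_h$ is a diffeomorphism of $\R^N$ taking $K$ to $K_h$. We then set $A_hf=(A(f\circ\Phi_h^{-1}))\circ\Phi_h$.

\begin{lem}\label{ops}
Let $h\in\cS_1(K)$ satisfy $\|h\|_{C^1}\preceq\e^b$ with $b>0$. Then $A_h$ and $R$ map $\cS^a_\sigma$ into itself, and $|A_hf-Af|_\rho\preceq\e^{a+b}$ for $f\in\cS_\sigma^a$.
\end{lem}

\begin{proof}
Write $\Phi=\Phi_h$. By Lemma \ref{interp}, all derivatives of $X_h$ in $x$ and $\log\e$ are $\preceq\e^b$. Consider the operators whose kernels are finite sums of terms
$$
c(x,x',\e)\,\e^{-N}\mathcal K\big((\Phi(x)-\Phi(x'))/\e\big),
$$
where $\mathcal K$ is good and $c$ is bounded with all its derivatives in $x,x',\log\e$. By \eqref{conv} they are bounded for $|\cdot|_\rho$.

This class is stable under commutation with $\mathcal D_\sigma$. Indeed, commuting with $Y\cdot\nabla$ applies $Y(x)\cdot\nabla_x+Y(x')\cdot\nabla_{x'}+\dive Y(x')$ to the kernel, and commuting with $\e\partial_\e$ applies $\e\partial_\e$. These derivations turn $\Phi(x)-\Phi(x')$ into a difference $\Psi(x)-\Psi(x')$. This equals $B(x,x',\e)(\Phi(x)-\Phi(x'))$, where the matrix $B$ is an average of $D(\Psi\circ\Phi^{-1})$ and has entries of the same type as $c$. Finally, $x_i\partial_j\mathcal K$ is good. Hence the operators of the class preserve $\cS^a_\sigma$.

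Now write $A$ as the product of $A(1-\e^2\Delta)^{-1}$ and $1-\e^2\Delta$, and conjugate both factors by $\Phi$. The first factor belongs to our class, and by the mean value theorem the conjugation changes its kernel by $O(\|h\|_{C^1}\kappa_\e(x-x'))$. The second is a polynomial in the $\e\partial_i$, whose coefficients change by $\preceq\e^b$. This proves the statements on $A_h$.

Let $g\in\cS_\sigma^a$ and $f=Rg$. Then $|f|_\rho\le C\e^a$ by \eqref{conv} and \eqref{compare}. Moreover, $f=(A+M)^{-1}g+\mathcal Tf$, where $\mathcal T=(A+M)^{-1}(M-V)$ is a contraction of $L^\infty$. Difference quotients show that each $\bD f$ is bounded for fixed $\e$. By the commutation property with $h=0$ and induction on the length of $\bD$, we get $|(I-\mathcal T)\bD f|_\rho\le C\e^a$. Since $(I-\mathcal T)^{-1}=I+R(M-V)$ is bounded for $|\cdot|_\rho$, we conclude that $f\in\cS_\sigma^a$.
\end{proof}

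The energy of $(P_\e)$, divided by $\e^n$, is $E_\e(u)=\frac12\la(A+V)u,u\ra-\frac1{p+1}\la u_+^p,u\ra$. We will work with
$$
\cE(h,v)=E_\e(v\circ\Phi_h^{-1}).
$$
For $(x,\zeta)\in\R^{2N}$ write
$$
x'=x+\e\zeta,\qquad\delta f=f(x')-f(x),\qquad d\omega=\tfrac12C(N,s)\,\e^{-n}|\zeta|^{-N-2s}dx\,d\zeta .
$$
A change of variables gives
\begin{equation}\label{energy}
\cE(h,v)=\frac12\int\Theta_h\,(\delta v)^2d\omega+\e^{-n}\int_{\R^N}\Big(\frac12(V\circ\Phi_h)v^2-\frac{v_+^{p+1}}{p+1}\Big)J_h\,dx,
\end{equation}
where
\begin{equation}\label{Theta}
\Theta_h=J_h(x)J_h(x')\Big|\frac{\zeta}{|\zeta|}+\frac{\delta X_h}{\e|\zeta|}\Big|^{-N-2s},\qquad
\frac{\delta X_h}{\e|\zeta|}=\Big(\int_0^1DX_h(x+t\e\zeta)\,dt\Big)\frac\zeta{|\zeta|}.
\end{equation}
The advantage of \eqref{energy} is that differentiation in $h$ produces no negative power of $\e$. Variations of $(h,v)$ are denoted by $\xi_i=(h_i,\psi_i)$, with $h_i$ smooth and $\psi_i\in H^1\cap L^\infty$. They are measured by
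$$
\|\xi_i\|=\|h_i\|_{H^1(K)}+|\psi_i|_2+|\e\nabla\psi_i|_2 .
$$

Let $H_i$ be the maximal function on $K$ of $|h_i|+|\nabla h_i|$, composed with $\pi$ on $\{d\le d_0\}$ and extended by zero. Put $\bar H_i=H_i(x)+H_i(x')$. The pointwise inequality $|h_i(y)-h_i(y')|\le C|y-y'|(H_i(y)+H_i(y'))$, see \cite{Haj}, gives $|\delta X_{h_i}|\le C\e|\zeta|\bar H_i$. Also $|X_{h_i}|+|DX_{h_i}|\le CH_i$. Hence the derivatives of $\Theta_h$ with respect to $h$ satisfy
\begin{equation}\label{dTheta}
|\Theta_h'h_1|\le C\bar H_1,\qquad|\Theta_h''[h_1,h_2]|\le C\bar H_1\bar H_2 .
\end{equation}
In the next three formulas, either $H=H_i$ and $\|H\|=\|h_i\|_{H^1}$, or $H=\|H\|=1$. With $\gamma_0=s/(N+2s)$, the maximal theorem and integration in the normal variable give
\begin{equation}\label{Hrho}
\e^{-n}\int_{\R^N} H^2\rho^{1-\gamma_0}dx\le C\|H\|^2 .
\end{equation}
If $|f|+|\e\nabla f|\le\min\{C\rho,t\}$, then $(\delta f)^2\le Ct\min\{1,|\zeta|^2\}(\rho(x)+\rho(x'))$. By \eqref{conv}, $\int(\delta f)^2|\zeta|^{-N-2s}d\zeta\le Ct\rho(x)$. Since $\omega$ is symmetric in $x$ and $x'$,
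\begin{equation}\label{basic}
\int\bar H^2(\delta f)^2d\omega\le Ct\|H\|^2 .
\end{equation}
For $f=W$ and $r\ge1$, the same $\zeta$-integral is at most $C\min\{\rho(x),r^{-2s}\}$ if $d(x)\ge\e r$, or if it is restricted to $|\zeta|\ge r$. By symmetry and \eqref{Hrho},
\begin{equation}\label{tail}
\int_{\Omega_r^c}\bar H^2(\delta W)^2d\omega\le Cr^{-\gamma}\|H\|^2,\qquad\mbox{where }\ \Omega_r=\{d(x)\le2\e r,\ |\zeta|\le r\}.
\end{equation}

\begin{lem}\label{cont}
The forms $\cE'(0,W)$ and $\cE''(0,W)$ are bounded for $\|\cdot\|$, uniformly in $\e$. If $t$ is small, $\|h\|_{C^1}\le t$ and $|v-W|+|\e\nabla(v-W)|\le\min\{C\rho,t\}$, then
$$
\|\cE'(h,v)-\cE'(0,W)\|+\|\cE''(h,v)-\cE''(0,W)\|\le Ct^\gamma .
$$
\end{lem}

\begin{proof}
The nonlocal part of $\cE''(h,v)[\xi_1,\xi_2]$ is the $\omega$-integral of
\begin{equation}\label{hess}
\Theta_h\,\delta\psi_1\delta\psi_2+(\Theta_h'h_1)\,\delta v\,\delta\psi_2+(\Theta_h'h_2)\,\delta v\,\delta\psi_1+\tfrac12\Theta_h''[h_1,h_2](\delta v)^2 ,
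\end{equation}
and that of $\cE'(h,v)\xi_2$ is the integral of $\Theta_h\delta v\,\delta\psi_2+\frac12(\Theta_h'h_2)(\delta v)^2$. We have $\int(\delta\psi_i)^2d\omega\le C\|\xi_i\|^2$. So these integrals are bounded, by \eqref{dTheta}, \eqref{basic} and the Cauchy--Schwarz inequality. Replacing $h$ by $0$ changes $\Theta_h$ by $O(t)$, and its derivatives by $O(t)$ times the majorants in \eqref{dTheta}. Replacing $v$ by $W$ costs $O(t^{1/2})$, by \eqref{basic} with $f=v-W$.

The local terms of $\cE''$ are bounded by multiples of $|\psi_1\psi_2|$, $\rho H_i|\psi_j|$ and $\rho^2H_1H_2$. They change by at most $Ct^{\min\{1,p-1\}}|\psi_1\psi_2|$, $C(t\rho)^{1/2}H_i|\psi_j|$ and $Ct\rho H_1H_2$, and \eqref{Hrho} applies. The local terms of $\cE'$ are of the last two types, with $H_1$ replaced by $1$.
\end{proof}

The limit of $\cE$ is obtained by freezing the coefficients at $y\in K$. With $B=D\Phi_h(y)$, $\mu=V(y+h(y))$ and $\varphi\in H^s(\nu_y)$, put
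\begin{multline*}
e_y(h,\varphi)=\frac{C(N,s)}4\int_{\nu_y}\int_{\R^N}\frac{(\det B)^2\,(\varphi(z+\zeta^\perp)-\varphi(z))^2}{|B\zeta|^{N+2s}}\,d\zeta\,dz\\
+\det B\int_{\nu_y}\Big(\frac\mu2\varphi^2-\frac{\varphi_+^{p+1}}{p+1}\Big)dz .
\end{multline*}
Let $Q_1$ and $Q_2$ be the integrals over $K$ of the first and second differentials of $e_y$ at $(0,\bar w(y,\cdot))$. They are bounded forms on $H^1(K)\times L^2_yH^1_z$. We also set
$$
L_y=(-\Delta_z)^s+V(y)-p\bar w^{p-1},\qquad \dot w=\partial_\mu w_\mu|_{\mu=V(y)},\qquad\dot w_h=(\nabla V(y)\cdot h(y))\,\dot w ,
$$
and $c_w=(\frac12-\frac1{p+1})\int_{\R^n}w^{p+1}>0$.

\begin{lem}\label{limit}
We have $Q_1(h_1,\varphi_1)=c_w\cM'(0)h_1$ and
$$
Q_2[(h_1,\varphi_1),(h_2,\varphi_2)]=c_w\int_K\cJ h_1\cdot h_2+\int_K\int_{\nu_y}(\varphi_2-\dot w_{h_2})\,L_y(\varphi_1-\dot w_{h_1})\,dz\,dy .
$$
\end{lem}

\begin{proof}
The matrix $B$ is the identity on $\nu_y$ and maps $T_yK$ onto the tangent space of $K_h$. Let $\mathcal A$ be the Jacobian of $B|_{T_yK}$, which is the volume element of $K_h$. Let $\mathcal O$ be the orthogonal projection from $\nu_y$ to the normal space $\nu'$ of $K_h$. Then $\det B=\mathcal A\,|\det\mathcal O|$, and the projection of $B\zeta$ onto $\nu'$ is $\mathcal O\zeta^\perp$. Substituting $\zeta'=B\zeta$, $z'=\mathcal Oz$ and using Plancherel's theorem on $\nu'$, we find
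$$
e_y(h,\varphi)=\mathcal A\,I_\mu(\varphi\circ\mathcal O^{-1}),\qquad I_\mu(u)=\int_{\R^n}\Big(\frac12|(-\Delta)^{s/2}u|^2+\frac\mu2u^2-\frac{u_+^{p+1}}{p+1}\Big).
$$
Thus $\varphi_h=w_\mu\circ\mathcal O$ satisfies
$$
\partial_\varphi e_y(h,\varphi_h)=0,\qquad \int_Ke_y(h,\varphi_h)\,dy=\int_Kc_w\mu^\theta\mathcal A\,dy=c_w\cM(h).
$$
By Lemma \ref{decay}, $\varphi_h$ depends smoothly on $(h(y),\nabla h(y))$. Since $|\mathcal Oz|=|z|(1+O(|Dh|^2))$, its differential at $h=0$ is $h\mapsto\dot w_h$. The two identities give the formula for $Q_1$. Differentiating them also gives
$$
Q_2[(h_1,\dot w_{h_1}),(0,\varphi)]=0,\qquad Q_2[(h_1,\dot w_{h_1}),(h_2,\dot w_{h_2})]=c_w\cM''(0)[h_1,h_2].
$$
On pairs $(0,\varphi)$ the form $Q_2$ is that of $L_y$, and the lemma follows by bilinearity.
\end{proof}

A \emph{test pair} is a family $\xi_i\in\cS_\sigma(K)\times\cS_\sigma$ with $\|\xi_i\|\preceq1$. We write $\xi_i^\sharp=(h_i,\psi_i^\sharp)$.

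\begin{lem}\label{freeze}
Let $0<\tau\le\sigma/(2n+6)$ and $r=\e^{-\tau}$. Let $\xi_1,\xi_2$ be test pairs, with $\psi_1$ supported in $\{d\le\e r\}$. Then
$$
\cE'(0,W)\xi_2-c_w\cM'(0)h_2\preceq\e^\gamma,\qquad\cE''(0,W)[\xi_1,\xi_2]-Q_2[\xi_1^\sharp,\xi_2^\sharp]\preceq\e^\gamma .
$$
\end{lem}

\begin{proof}
Each nonlocal integrand, see \eqref{hess}, is bounded by a product of two factors of size $\preceq1$ in $L^2(\omega)$, one of which is $|\delta\psi_1|$ or $\bar H|\delta W|$. Outside $\Omega_r$ we have $\delta\psi_1=0$ unless $|\zeta|>r$, and $\int_{|\zeta|>r}(\delta\psi_1)^2d\omega\le Cr^{-2s}|\psi_1|_2^2$. Together with \eqref{tail}, this shows that $\Omega_r^c$ contributes $\preceq\e^\gamma$. The same is true for $Q_1$ and $Q_2$ outside $\{|z|\le2r,\ |\zeta|\le r\}$, and for all local terms outside $\{|z|\le2r\}$.

Now fix $\zeta$ with $|\zeta|\le r$, and let $\|\cdot\|_r$ be the norm of $L^2(\{|z|\le2r\},dy\,dz)$. Put $x=y+\e z$ and $\tilde x=x+\e\zeta^\perp$. We have $x'-\tilde x=\e P(y)\zeta$, and $\sP=P(y)+O(\e r)$ on the segment from $\tilde x$ to $x'$. For $t\in[0,1]$, the map $x\mapsto\tilde x+t(x'-\tilde x)$ is $O(\e r)$-close to the identity in $C^1$. The columns of $\sP$ are tangent to $K$, so Lemma \ref{interp} gives
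$$
\|\psi_i(x')-\psi_i(\tilde x)\|_r\le C|\zeta|\big(|\e\sP\nabla\psi_i|_2+\e r|\e\nabla\psi_i|_2\big)\preceq|\zeta|\,r\e^\sigma .
$$
In the same way, $|W(x')-W(\tilde x)|\le C|\zeta|r\e$ pointwise. The differences $\psi_i(\tilde x)-\psi_i(x)$ and $W(\tilde x)-W(x)$ are exactly those which occur in $Q_1$ and $Q_2$. Moreover, $\|\delta\psi_i\|_r\preceq|\zeta|$ and $|\delta W|\le C|\zeta|$.

Next, $\|h_i\|_{H^2}\preceq\e^{\sigma-1}$ by Lemma \ref{interp}. Hence, uniformly for $t\in[0,1]$,
$$
\|DX_{h_i}(x+t\e\zeta)-DX_{h_i}(y)\|_r\le C\e r^{1+n/2}\|h_i\|_{H^2}\preceq r^{1+n/2}\e^\sigma,\qquad\|DX_{h_i}(y)\|_r\preceq r^{n/2}.
$$
By \eqref{Theta}, $\Theta_0'h_i$ and $\Theta_0''[h_1,h_2]$ are linear and bilinear in the values of $DX_{h_i}$ on the segment $[x,x']$. Replacing these values by $DX_{h_i}(y)$ gives the coefficients of $Q_1$ and $Q_2$. Finally, $j=1+O(\e r)$.

Thus, apart from the factor $|\zeta|^{-N-2s}$, the integrands differ by $\preceq|\zeta|^2r^{n+1}\e^\sigma$ in $L^1(dy\,dz)$, uniformly in $\zeta$. Integration over $|\zeta|\le r$ gives an error $\preceq r^{n+3}\e^\sigma\le\e^{\sigma/2}$. In the local terms one only has to freeze $j$, $V$, its derivatives and $DX_{h_i}$ at $y$, and the same estimates apply.
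\end{proof}

So far $(V_1)$ and $(V_2)$ have not been used. We assume them from now on. To return from $\cE$ to the equation, let $u=v\circ\Phi_h^{-1}$ with $v$ smooth, and define
$$
g(h,v)=J_h\,S(u)\circ\Phi_h,\qquad L_{h,v}=J_h\big(A_h+V\circ\Phi_h-pv_+^{p-1}\big),
$$
$$
T\xi_i=\psi_i-\nabla v\cdot(D\Phi_h)^{-1}X_{h_i}.
$$
The variation of $u$ in the direction $\xi_i$ is $u_i=(T\xi_i)\circ\Phi_h^{-1}$. By the chain rule,
\begin{align}
\cE'(h,v)\xi_2&=\la g(h,v),T\xi_2\ra,\label{first}\\
\cE''(h,v)[\xi_1,\xi_2]&=\la L_{h,v}T\xi_1,T\xi_2\ra+\la g(h,v),T_2(\xi_1,\xi_2)\ra,\label{second}
\end{align}
where $-T_2(\xi_1,\xi_2)=(\nabla u_1\circ\Phi_h)\cdot X_{h_2}+(\nabla u_2\circ\Phi_h)\cdot X_{h_1}+(D^2u\circ\Phi_h)[X_{h_1},X_{h_2}]$.

Let $v\in\cS_1^0$, and let $h$ be as in Lemma \ref{ops}. For any $g\in\cS_\sigma$ we have $\la g,T\xi_2\ra=\la g,\psi_2\ra+\int_KF_g\cdot h_2$, where $F_g\in\cS_\sigma(K)$ is given by
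\begin{equation}\label{force}
\e F_g(y)=-\int_{\nu_y}g^\sharp(y,z)\,\big[(D\Phi_h)^{-T}\e\nabla v\big]^\perp(y+\e z)\,j(y,\e z)\,dz .
\end{equation}
We measure errors in the norm $|g|_*=|g|_2+\|F_g\|_{H^{-1}}$, which depends on $(h,v)$. By \eqref{force}, $|g|_*\le C\e^{-1}|g|_2$. Moreover,
\begin{equation}\label{dual}
|g|_*\preceq\e^a\quad\mbox{if }\ \la g,T\xi_2\ra\preceq\e^a\ \mbox{ for every test pair }\xi_2 .
\end{equation}
To see this, suppose that the supremum $a'$ of the exponents with $|g|_*\preceq\e^{a'}$ is less than $a$. Let $\Delta^\perp$ be the Laplacian of the normal bundle. By Lemma \ref{interp}, $\e^{-a'}((1-\Delta^\perp)^{-1}F_g,g)$ is a test pair. It gives $|g|_*^2\preceq\e^{a+a'}$, a contradiction.

The function $W$ has compact support, so we first give it a positive tail. Set
$$
v_0=R(W^p).
$$
Then $v_0\in\cS_1^0$. Also $v_0\asymp\rho$, by \eqref{compare}, the lower bound on $G_M$, and the fact that $W\ge c$ on $\{d\le\e\}$. Lemma \ref{freeze}, $(V_1)$ and \eqref{dual} give $|S(W)|_2\preceq\e^\gamma$. Since $v_0-W=-RS(W)$, Lemma \ref{interp} shows that $v_0-W$ and $\e\nabla(v_0-W)$ are uniformly $\preceq\e^\gamma$. Lemmas \ref{cont} and \ref{freeze} and \eqref{dual} then give $|S(v_0)|_*\preceq\e^\gamma$ at the pair $(0,v_0)$. Finally,
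$$
|S(v_0)|=|W^p-v_0^p|\le C\min\{\rho^p,\e^\gamma\}\le C\e^{\gamma(1-1/p)}\rho .
$$
We can therefore fix, once and for all, $b\in(0,1)$ such that
\begin{equation}\label{start}
|v_0-W|_\infty+|S(v_0)|_\rho+|S(v_0)|_*\preceq\e^{2b}.
\end{equation}

A pair $(h,v)\in\cS_1(K)\times\cS_1$ is called \emph{admissible} if
$$
\|h\|_{C^1}+|v-v_0|_\rho\preceq\e^b .
$$
For such a pair, $v\in\cS_1^0$ and $v\asymp\rho$. Hence $|\bD v^t|\le C\rho^t$ for every $t>0$, although the power function need not be smooth at zero. By Lemma \ref{ops} and \eqref{start}, $T$ and $L_{h,v}$ take slow families to slow families, and
\begin{equation}\label{adm}
g(h,v)\in\cS_1,\qquad|g(h,v)|_\rho\preceq\e^b,\qquad\|\cE''(h,v)-\cE''(0,W)\|\preceq\e^\gamma .
\end{equation}
The last bound is Lemma \ref{cont} with $t=\e^{b/2}$.

The following approximate inversion of $\cE''$ is the main step of the paper.

\begin{lem}\label{step}
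Let $(h,v)$ be admissible, $0<\sigma\le1$, and let $g\in\cS_\sigma$ satisfy $|g|_*\preceq\e^a$. There is $\xi_1\in\cS_\sigma(K)\times\cS_\sigma$ with $\|\xi_1\|\preceq\e^a$ and
$$
\cE''(0,W)[\xi_1,\xi_2]-\la g,T\xi_2\ra\preceq\e^{a+\gamma}\quad\mbox{for every test pair }\xi_2 .
$$
The exponent $\gamma$ does not depend on $a$, $g$ or $(h,v)$. If $\sigma=1$, $a\ge2b$ and $|g|_\rho\preceq\e^b$, then also $|\psi_1|_\rho\preceq\e^b$.
\end{lem}

\begin{proof}
The construction is linear in $g$, so we take $a=0$ until the last paragraph. Put
$$
\tau=\min\Big\{\frac\sigma{2n+6},\frac b{n+2s}\Big\},\qquad r=\e^{-\tau},\qquad g_\ins=\beta_{\sqrt r}\,g,\qquad g_\out=g-g_\ins,
$$
and $\psi_\out=Rg_\out$. By Lemmas \ref{interp} and \ref{ops}, $(0,\psi_\out)$ is a test pair.

\begin{claim}\label{c1}
$\cE''(0,W)[(0,\psi_\out),\xi_2]-\la g_\out,\psi_2\ra\preceq\e^\gamma$.
\end{claim}

The left side equals $-\la pW^{p-1}\psi_\out,\psi_2\ra+\cE''(0,W)[(0,\psi_\out),(h_2,0)]$. By \eqref{conv} and \eqref{compare}, $|\la d/\e\ra^{-t_0}\psi_\out|_2\preceq r^{-t_0/2}$, which takes care of the first term. For the second, let $\psi'=\beta_{r^{1/4}}\psi_\out$. Then $|\psi'|_2\preceq r^{-t_0/4}$, so $\|(0,\psi')\|\preceq\e^\gamma$ by Lemma \ref{interp}, and Lemma \ref{cont} applies. The remainder $\psi''=\psi_\out-\psi'$ vanishes for $d\le\e r^{1/4}/2$, so $\delta\psi''=0$ on $\Omega_{r^{1/4}/6}$. Its contribution is $\preceq\e^\gamma$ by \eqref{Hrho} and \eqref{tail}. This proves Claim \ref{c1}.

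\medskip
Let $\Pi_y$ be the orthogonal projection of $L^2(\nu_y)$ onto $\ker L_y$. By \eqref{FLS}, this kernel is spanned by the components of $\nabla_z\bar w$.

\begin{claim}\label{c2}
$\|\Pi_yg_\ins^\sharp\|_{L^2(dy\,dz)}\preceq\e^\gamma$.
\end{claim}

Since $\|F_g\|_{H^{-1}}\preceq1$, Lemma \ref{interp} gives $\|\e F_g\|_{L^2}\preceq\e^\sigma$. On the support of $g^\sharp$, the factor multiplying $g^\sharp$ in \eqref{force} differs from $\nabla_z\bar w$ by at most $C\min\{\e^{b/2},\la z\ra^{-n-2s}\}$. This is $O(\e^\gamma)$ in $L^2(\nu_y)$. Hence $\int g^\sharp\nabla_z\bar w\,dz$ is $\preceq\e^\gamma$ in $L^2(K)$. The same holds for $g_\out^\sharp$, because $\nabla_z\bar w$ is $O(\e^\gamma)$ in $L^2(|z|\ge\sqrt r/2)$. This proves Claim \ref{c2}.

\medskip
The essential spectrum of $L_y$ is $[V(y),\infty)$, so $L_y+\Pi_y$ is invertible. Using also $(V_2)$, define
$$
\varphi=(L_y+\Pi_y)^{-1}g_\ins^\sharp,\qquad h_1=c_w^{-1}\cJ^{-1}\Big(F_g+(\nabla V)^\perp\int_{\nu_y}g_\ins^\sharp\,\dot w\,dz\Big),
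$$
$$
\psi_\ins(y+\e z)=\beta(|z|/r)\,(\varphi+\dot w_{h_1})(y,z),\qquad\xi_1=(h_1,\psi_\ins+\psi_\out).
$$
By elliptic regularity, $h_1\in\cS_\sigma(K)$ and $\|h_1\|_{H^1}\preceq1$.

To see that $\psi_\ins$ is slow, trivialize the normal bundle locally and conjugate $L_y+\Pi_y$ by an invertible affine map of $\R^n$. By Lemma \ref{decay} and the homogeneity of $|\eta|^{2s}$, the result depends smoothly on $y$ and on the affine map, as an operator from $H^{2s}$ to $L^2$. So does its inverse. Hence all iterated commutators of $(L_y+\Pi_y)^{-1}$ with $\partial_{y_i}$, $\partial_{z_j}$ and $z_i\partial_{z_j}$ are bounded on $L^2(\R^n)$. It follows that all derivatives \eqref{fermi} of $\varphi$ are bounded in $L^2(\nu_y)$, uniformly in $y$, by constants times one fixed power of $\e$. By the Sobolev inequality in $z$ the same holds pointwise, and so $\psi_\ins\in\cS_\sigma$. The commutator bounds and Lemma \ref{interp} also give $\|\varphi\|_{L^2_yH^2_z}\preceq1$. Thus $(h_1,\psi_\ins)$ is a test pair.

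We have $L_y\varphi=(1-\Pi_y)g^\sharp_\ins$, and $\Pi_y\dot w=0$ because $\dot w$ is radial. By Lemma \ref{limit},
\begin{equation}\label{exact}
Q_2[(h_1,\varphi+\dot w_{h_1}),\xi_2^\sharp]=\int_KF_g\cdot h_2+\int_K\int_{\nu_y}\psi_2^\sharp\,(1-\Pi_y)g^\sharp_\ins\,dz\,dy .
\end{equation}
By Claim \ref{c2}, the last integral is $\la g_\ins,\psi_2\ra$ up to an error $\preceq\e^\gamma$. To estimate the effect of the cutoff, write $\varphi=G_{V(y)}*(p\bar w^{p-1}\varphi+(1-\Pi_y)g_\ins^\sharp)$ on $\nu_y$. The weighted bound in \eqref{conv}, in dimension $n$, gives $\|\la z\ra^{t_0}\varphi\|_{L^2}\preceq r^{t_0/2}$. Therefore $(1-\beta(|z|/r))(\varphi+\dot w_{h_1})$ is $\preceq\e^\gamma$ in $L^2$, and by interpolation also in $L^2_yH^1_z$. So we may replace $\varphi+\dot w_{h_1}$ by $\psi_\ins^\sharp$ in \eqref{exact}. Lemma \ref{freeze} now gives
$$
\cE''(0,W)[(h_1,\psi_\ins),\xi_2]-\int_KF_g\cdot h_2-\la g_\ins,\psi_2\ra\preceq\e^\gamma .
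$$
Adding Claim \ref{c1}, we obtain the first assertion.

For the last assertion, $|\psi_\out|_\rho\le C|g|_\rho\preceq\e^b$. By Lemma \ref{interp} and the choice of $\tau$, $|\psi_\ins|_\rho\le Cr^{n+2s}|\psi_\ins|_\infty\preceq\e^{a-b}$.
\end{proof}

\begin{thm}\label{approx}
For every $m$ there is an admissible pair with $|g(h,v)|_2+|g(h,v)|_\infty\preceq\e^m$.
\end{thm}

\begin{proof}
Suppose that $(h,v)$ is admissible and $|g(h,v)|_*\preceq\e^a$ with $a\ge2b$. By \eqref{start}, this holds for $(0,v_0)$. Apply Lemma \ref{step} with $\sigma=1$ and $g=g(h,v)$. By \eqref{adm}, the last assertion of that lemma, and Lemma \ref{interp}, the pairs $(h,v)-t\xi_1$ are admissible, uniformly for $t\in[0,1]$. For a test pair $\xi_2$, \eqref{first} and \eqref{adm} give
$$
\cE'((h,v)-\xi_1)\xi_2=\la g,T\xi_2\ra-\int_0^1\cE''((h,v)-t\xi_1)[\xi_1,\xi_2]\,dt\preceq\e^{a+\gamma}.
$$
By \eqref{first} and \eqref{dual}, the pair $(h,v)-\xi_1$ satisfies our hypothesis with $a+\gamma$ in place of $a$. Since $\gamma$ is the same at each step, we reach $a\ge m$ after finitely many steps. The uniform bound follows from Lemma \ref{interp}.
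\end{proof}

\begin{cor}\label{solve}
Let $(h,v)$ be given by Theorem \ref{approx} with $m\ge n+3$. If $g\in\cS_\sigma$ and $|g|_2\le C$, there is $f\in\cS_\sigma$ with
$$
|f|_2\preceq\e^{-2}\quad\mbox{and}\quad|L_{h,v}f-g|_2\to0 .
$$
\end{cor}

\begin{proof}
Since $v\in\cS_1^0$, we have $|T\xi_1|_2\le C\e^{-1}\|\xi_1\|$ and $\int|T_2(\xi_1,\xi_2)|\,dx\le C\e^{-2}\|\xi_1\|\|\xi_2\|$. So the last term of \eqref{second} is a bilinear form of norm $\preceq\e^{m-n-2}\le\e$. Suppose that $|g|_*\preceq\e^a$. Then Lemma \ref{step}, \eqref{adm}, \eqref{second} and \eqref{dual} give a slow $\xi_1$ with
$$
|T\xi_1|_2\preceq\e^{a-1},\qquad|g-L_{h,v}T\xi_1|_*\preceq\e^{a+\gamma}.
$$
We start with $a=-1$ and repeat the argument on the remainder, which is slow, until $a>0$. The sum of the functions $T\xi_1$ is the required $f$.
\end{proof}

\section{The eigenvalue variation method}

Fix $m\ge n+3$ and the pair $(h,v)$ of Theorem \ref{approx}. Put
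$$
\Phi=\Phi_h,\qquad U=v\circ\Phi^{-1},\qquad q=V-pU^{p-1},\qquad L_\e=A+q,\qquad d_\e=\dist(\cdot,K_h).
$$
The operator $L_\e$ is self-adjoint with domain $H^{2s}$, depends smoothly on $\e>0$, and has essential spectrum in $[V_0,\infty)$. In this section $\phi$ denotes any real eigenfunction with
\begin{equation}\label{eig}
L_\e\phi=\lambda\phi,\qquad|\phi|_2=1,\qquad|\lambda|\le\e^3 .
\end{equation}
Then $|A\phi|_2\le C$, and $\phi\in H^j$ for all $j$. As in \eqref{compare}, $|\phi|\le C\kappa_\e*(U^{p-1}|\phi|)$. Since $d_\e\circ\Phi\asymp d$ and $|d-d_\e|\le\|h\|_{C^0}$, \eqref{conv} gives
\begin{equation}\label{loc}
|\la d_\e/\e\ra^{t_0}\phi|_2\le C,\qquad|\min\{d,1\}\phi|_2\le C\e^\gamma .
\end{equation}

Let $\Lambda=\e\nabla(-\e^2\Delta)^{(s-1)/2}$. Its symbol is $i\ell(\e\eta)$ with $\ell(\eta)=\eta|\eta|^{s-1}$, and $\sum_j\Lambda_j^*\Lambda_j=A$. Let $c$ be a fixed smooth function which is constant outside a compact set, and let $\ell_0$ be a symbol which is H\"older continuous on $\R^N$ with exponent $t\in(0,1]$. Young's inequality on the Fourier side gives
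\begin{equation}\label{comm}
\|[c,\ell_0(-i\e\nabla)]\|_{L^2\to L^2}\le C\e^t .
\end{equation}
This applies to $\ell$ with $t=s$. If $c$ vanishes on $K$, then \eqref{loc} and $|\Lambda_i^*\Lambda_j\phi|_2\le|A\phi|_2$ yield
\begin{equation}\label{vanish}
\la c\Lambda_i\phi,\Lambda_j\phi\ra=\la c\phi,\Lambda_i^*\Lambda_j\phi\ra+O(\e^s)=O(\e^\gamma).
\end{equation}

The quantity $|\sP\Lambda\phi|_2$ measures the oscillation of $\phi$ along $K$ at scale $\e$. We show first that it cannot be as small as a power of $\e$.

\begin{lem}\label{osc}
Let $\alpha>0$. For small $\e$, every $\phi$ as in \eqref{eig} satisfies $|\sP\Lambda\phi|_2\ge\e^\alpha$.
\end{lem}

\begin{proof}
Suppose that this fails along a sequence $\e\to0$, and put $2\sigma=\min\{\alpha,1-s,b/2\}$. Since $\sigma<1$, no regularity in $\e$ is required in $\cS_\sigma$, and we extend all families by zero outside the sequence. We will approximate $\phi\circ\Phi$ by a slow family.

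Let $\phi_1=e^{t\e^2\Delta}\phi$ and $\phi_2=\beta_r\,(\phi_1\circ\Phi)$. We have $|\phi_1-\phi|_2\le t^s|A\phi|_2$. By \eqref{loc}, we can fix $t$ small and $r$ large, independent of $\e$, so that
$$
|\phi_2-\phi\circ\Phi|_2\le1/4 .
$$
Each derivative of $\phi_2$ with respect to $z$ is bounded in $L^2(dy\,dz)$. Moreover, $\e\nabla\phi_1=\ell_0(-i\e\nabla)\Lambda\phi$ with $\ell_0(\eta)=|\eta|^{1-s}e^{-t|\eta|^2}$. By \eqref{comm},
$$
|\e\sP\nabla\phi_1|_2\le C(\e^\alpha+\e^{1-s}).
$$
On $\{|z|\le r\}$, the field $\partial_{y_i}$ differs by $O(\e)$ from a vector of $T_yK$, and it annihilates $\beta_r$. Since $\|h\|_{C^1}\le\e^{b/2}$, we get $\|\partial_{y_i}\phi_2\|_{L^2(dy\,dz)}\le C\e^{2\sigma-1}$ in each chart.

Split $\phi_2$ by a partition of unity on $K$, mollify each piece in $y$ at scale $\e^{1-\sigma}$, and call the sum $g$. Then $|g-\phi_2|_2\le C\e^\sigma$. The function $g$ is supported in $\{|z|\le r\}$, and each of its derivatives \eqref{fermi} is uniformly $O(\e^{-k/2})$. Hence $g\in\cS_\sigma$, and $\la g,\phi\circ\Phi\ra\ge1/2$ for small $\e$. With $f$ given by Corollary \ref{solve},
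$$
\la g,\phi\circ\Phi\ra=\la L_\e(f\circ\Phi^{-1}),\phi\ra+o(1)=\lambda\la f\circ\Phi^{-1},\phi\ra+o(1)\to0,
$$
because $|\lambda|\le\e^3$ and $|f|_2\preceq\e^{-2}$. This is a contradiction.
\end{proof}

\begin{lem}\label{virial}
Every $\phi$ as in \eqref{eig} satisfies
$$
\la(\e\partial_\e L_\e)\phi,\phi\ra=2s|\sP\Lambda\phi|_2^2+O(\e^\gamma).
$$
Consequently $\la(\partial_\e L_\e)\phi,\phi\ra\ge1$ for small $\e$.
\end{lem}

\begin{proof}
Let $Y_0=\chi(x)(x-\pi x)$, a field which vanishes on $K$. The function $(\e\partial_\e+Y_0\cdot\nabla)W$ vanishes for $d<d_0/2$ and is $O(\e^{n+2s})$ elsewhere. Lemma \ref{interp}, applied to $v-W$, gives $|(\e\partial_\e+Y_0\cdot\nabla)v|\le C\min\{\rho,\e^{b/2}\}$. Since $v\asymp\rho$, it follows that $(\e\partial_\e+Y_0\cdot\nabla)v^{p-1}=O(\e^\gamma)$.

Define $Y$ by $Y\circ\Phi=\e\partial_\e\Phi+(D\Phi)Y_0$. This field is supported in a fixed compact set, and $Y-Y_0=O(\e^{b/2})$ in every $C^j$. By the chain rule, $((\e\partial_\e+Y\cdot\nabla)U^{p-1})\circ\Phi=(\e\partial_\e+Y_0\cdot\nabla)v^{p-1}$. Thus
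\begin{equation}\label{dq}
|(\e\partial_\e+Y\cdot\nabla)q|\le C(\e^\gamma+\min\{d,1\}).
\end{equation}

Put $\mathsf Y=Y\cdot\nabla+\frac12\dive Y$. As $\phi$ is an eigenfunction,
$$
0=\la[L_\e,\mathsf Y]\phi,\phi\ra=\la[A,\mathsf Y]\phi,\phi\ra-\la(Y\cdot\nabla q)\phi,\phi\ra .
$$
We subtract this from $\la(\e\partial_\e L_\e)\phi,\phi\ra=\la(2sA+\e\partial_\e q)\phi,\phi\ra$ and use \eqref{dq} and \eqref{loc}. The result is
\begin{equation}\label{vir}
\la(\e\partial_\e L_\e)\phi,\phi\ra=\la(2sA-[A,\mathsf Y])\phi,\phi\ra+O(\e^\gamma).
\end{equation}
On the Fourier side, the operator $[A,\mathsf Y]-2s\sum_{i,j}\Lambda_i^*(\partial_iY_j)\Lambda_j$ has kernel
$$
i(2\pi)^{-N/2}\e^{2s}\,\widehat Y(\eta-\eta')\cdot\Big[\frac{\eta+\eta'}2\big(|\eta|^{2s}-|\eta'|^{2s}\big)-2s\big((\eta-\eta')\cdot\ell(\eta)\big)\ell(\eta')\Big].
$$
The bracket is at most $C|\eta-\eta'|^{1+s}(|\eta|+|\eta'|)^s$. Indeed, by homogeneity we may take $|\eta|+|\eta'|=1$. The bracket is then bounded, and it is $O(|\eta-\eta'|^2)$ for $|\eta-\eta'|\le1/4$ by Taylor's formula. By Young's inequality, the quadratic form of this operator at $\phi$ is at most $C\e^s|\Lambda\phi|_2|\phi|_2\le C\e^s$. So the right side of \eqref{vir} equals
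$$
2s\sum_{i,j}\la(\delta_{ij}-\partial_iY_{0,j})\Lambda_j\phi,\Lambda_i\phi\ra+O(\e^\gamma).
$$
The matrix $I-DY_0-\sP^2$ vanishes on $K$, and \eqref{vanish} gives the stated formula. The last assertion follows from Lemma \ref{osc} with $\alpha=\gamma/4$.
\end{proof}

\begin{cor}\label{gap}
Let $l\ge N+4$, and let $\cR_l$ be the set of those $\e$ for which $L_\e$ has spectrum in $(-\e^l,\e^l)$. Then $|\cR_l\cap(0,t)|\le Ct^{l-N}$ for small $t$.
\end{cor}

\begin{proof}
Let $\lambda_1(\e)\le\lambda_2(\e)\le\dots$ be the min-max values of $L_\e$. The function $q$ is uniformly bounded, and $q\ge V_0/2$ outside a fixed cube. Divide this cube into cubes of side comparable to $c\e$. If $f$ has mean zero on each of them and $c$ is small, the fractional Poincar\'e inequality gives $\la L_\e f,f\ra\ge\frac{V_0}2|f|_2^2$. Hence $\lambda_j(\e)\ge V_0/2$ for $j>C\e^{-N}$.

Each $\lambda_j$ is locally Lipschitz. At a point of differentiability where $|\lambda_j|\le\e^3$, first order perturbation theory \cite{K} gives $\lambda_j'=\la(\partial_\e L_\e)\phi,\phi\ra$ for some normalized eigenfunction $\phi$ with eigenvalue $\lambda_j$. So $\lambda_j'\ge1$ there, by Lemma \ref{virial}.

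Take $t$ so small that $t^l\le(t/2)^3$. On $[t/2,t]$, the truncation of $\lambda_j$ at the levels $\pm t^l$ is nondecreasing, with derivative at least $1$ almost everywhere on $\{|\lambda_j|<t^l\}$. This set therefore has measure at most $2t^l$. We sum over $j\le Ct^{-N}$, and then over dyadic intervals.
\end{proof}

\section{Proof of Theorem \ref{main}}

We begin with two observations, valid for any smooth $h$ which is small in $C^1$, with $d_\e=\dist(\cdot,K_h)$. First, $d_\e\circ\Phi_h=(1+O(\|h\|_{C^1}))\,d$. By Lemma \ref{decay},
\begin{equation}\label{WW}
\big|W-\big(w_{V(\cdot)}(d_\e/\e)\big)\circ\Phi_h\big|_\infty\le C(\e+\|h\|_{C^1}).
\end{equation}
Second, let $u$ solve $(P_\e)$ with $|u\circ\Phi_h-W|_\infty$ small enough. Then $u\ge c$ on $\{d_\e\le\e\}$, and $u^{p-1}\le V_0/2$ outside $\{d_\e\le C\e\}$. Since the Bessel kernels are positive,
$$
c\,(A+M)^{-1}\mathbf 1_{\{d_\e\le\e\}}\le u\le C\,(A+V_0/2)^{-1}\mathbf 1_{\{d_\e\le C\e\}} .
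$$
The bounds $c\la x\ra^{-N-2s}\le G_\mu\le C\kappa$ then give
\begin{equation}\label{asym}
u\circ\Phi_h\asymp\rho ,
\end{equation}
which is equivalent to \eqref{twosided}.

\medskip
\noindent\textbf{Proof of $i)$.} Fix an integer $l\ge N+4$, put $\alpha=\min\{1,p-1\}$, and choose $m$ with $\alpha(m-l-N)>l+N$. Let $U$, $L_\e$ and $\cR_l$ be the corresponding objects of Section 3, and let $\e\notin\cR_l$ be small. We work in $\mathcal X=L^2(\R^N)\cap L^\infty(\R^N)$, with its usual norm. By Theorem \ref{approx}, $\|S(U)\|_{\mathcal X}\preceq\e^m$.

If $f\in\mathcal X$ and $L_\e\varphi=f$, then $\|\varphi\|_{L^2}\le\e^{-l}\|f\|_{L^2}$ and $|\varphi|\le C\kappa_\e*(|\varphi|+|f|)$. Some convolution power of $\kappa$ belongs to $L^2$. Iterating the last inequality, we get $|\varphi|_\infty\le C|f|_\infty+C\e^{-N/2}\|\varphi\|_{L^2}$. So $L_\e^{-1}$ has norm at most $C\e^{-l-N/2}$ on $\mathcal X$.

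The equation $S(U+\varphi)=0$ reads
$$
\varphi=L_\e^{-1}\big(\mathcal N(\varphi)-S(U)\big),\qquad\mathcal N(\varphi)=(U+\varphi)_+^p-U^p-pU^{p-1}\varphi .
$$
On the ball of radius $\e^{m-l-N}$ in $\mathcal X$, the map $\mathcal N$ has Lipschitz constant at most $C\e^{\alpha(m-l-N)}\le C\e^{l+N}$. Also $\|L_\e^{-1}S(U)\|_{\mathcal X}\preceq\e^{m-l-N/2}$. The contraction principle gives a solution $\varphi$ in this ball. The function $u_\e=U+\varphi$ is nonzero and equals $R((u_\e)_+^p)$. Hence it is positive and solves $(P_\e)$.

The exponent $b$ does not depend on $l$. So there is $\e_l\in(0,1/2)$ such that $|\cR_l\cap(0,t)|\le t^{l-N-1}$ for $t\le\e_l$, and such that for $\e\in(0,\e_l]\setminus\cR_l$ the solution exists and satisfies
$$
\|h\|_{C^l}+|u_\e\circ\Phi_h-W|_\infty\le\e^{b/2}.
$$
We may assume that $\e_l$ decreases to zero. On $(\e_{l+1},\e_l]$ we use the solution and the field $h$ constructed for the index $l$, and we put
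$$
\cR=\bigcup_l\cR_l\cap(\e_{l+1},\e_l].
$$
For $t\le\e_l$ we have $|\cR\cap(0,t)|\le\sum_{j\ge l}t^{j-N-1}\le2t^{l-N-1}$. Finally, \eqref{profile} and \eqref{twosided} follow from \eqref{WW} and \eqref{asym}.

\medskip
\noindent\textbf{Proof of $ii)$.} The functions $W$ and $v_0$ are $\mathcal G$-invariant, and every operation in the construction of Lemma \ref{step} commutes with $\mathcal G$. For invariant data, $\cJ$ is therefore inverted only on equivariant fields, where it is invertible by assumption. This was the only use of $(V_2)$. Hence Theorem \ref{approx} gives an invariant $U$, and Corollary \ref{solve} holds for invariant $g$. Lemma \ref{osc} then holds for invariant $\phi$: in its proof we replace $g$ by its average over $\mathcal G$, which is still slow and has the same product with $\phi\circ\Phi$.

Suppose that $\phi$ is invariant and satisfies \eqref{eig}. Then $\Lambda\phi$ is the gradient of an invariant function, so it is orthogonal to the vector fields which generate $\mathcal G$. These fields span $T_yK$ at every $y\in K$. Therefore
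$$
|\sP\Lambda\phi|^2\le C\chi^2d^2|\Lambda\phi|^2\quad\mbox{in }\R^N .
$$
By \eqref{vanish}, $|\sP\Lambda\phi|_2^2=O(\e^\gamma)$, which contradicts Lemma \ref{osc} for small $\e$. Thus, for every small $\e$, the restriction of $L_\e$ to invariant functions has no spectrum in $[-\e^3,\e^3]$. The contraction argument of $i)$, with $l=N+4$, now works in the invariant subspace of $\mathcal X$ for every small $\e$.

\medskip
\noindent\textbf{Proof of $iii)$.} Let $v_\e=u_\e\circ\Phi_{h_\e}$. By \eqref{WW} and \eqref{asym}, $|v_\e-W|_\infty\to0$ and $v_\e\asymp\rho$. Apply the bootstrap at the beginning of the proof of Lemma \ref{decay}, on balls of radius $\e$, to $u_\e=(A+M)^{-1}(u_\e^p+(M-V)u_\e)$. It gives $|\e\nabla v_\e|+|\e^2D^2v_\e|\le C\rho$. By interpolation, $|\e\nabla(v_\e-W)|_\infty\to0$. So Lemma \ref{cont} applies to $(h_\e,v_\e)$ with $t\to0$.

Let $h_2$ be a fixed smooth normal field. By \eqref{first}, $\cE'(h_\e,v_\e)(h_2,0)=0$. Lemmas \ref{cont} and \ref{freeze} do not use $(V_1)$ or $(V_2)$, and they give
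$$
c_w\cM'(0)h_2=\lim_{\e\to0}\cE'(0,W)(h_2,0)=\lim_{\e\to0}\cE'(h_\e,v_\e)(h_2,0)=0 .
$$
This is $(V_1)$. \qed

\begin{thebibliography}{99}

\bibitem{AM} C. O. Alves and O. H. Miyagaki, Existence and concentration of solution for a class of fractional elliptic equation in $\R^N$ via penalization method, Calc. Var. Partial Differential Equations 55 (2016), Art. 47.

\bibitem{AMN} A. Ambrosetti, A. Malchiodi and W.-M. Ni, Singularly perturbed elliptic equations with symmetry: existence of solutions concentrating on spheres, Part I, Comm. Math. Phys. 235 (2003), 427--466.

\bibitem{ACD} W. Ao, H. Chan, A. DelaTorre, M. A. Fontelos, M. d. M. Gonz\'alez and J. Wei, On higher dimensional singularities for the fractional Yamabe problem: a non-local Mazzeo--Pacard program, arXiv:1802.07973.

\bibitem{CLW} H. Chan, Y. Liu and J. Wei, Existence and instability of deformed catenoidal solutions for fractional Allen--Cahn equation, arXiv:1711.03215.

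\bibitem{CZ} G. Chen and Y. Zheng, Concentration phenomenon for fractional nonlinear Schr\"odinger equations, arXiv:1305.4426.

\bibitem{CG} S. Cingolani and M. Gallo, On the fractional NLS equation and the effects of the potential well's topology, Adv. Nonlinear Stud. 21 (2021), 1--40.

\bibitem{DDW} J. D\'avila, M. del Pino and J. Wei, Concentrating standing waves for the fractional nonlinear Schr\"odinger equation, J. Differential Equations 256 (2014), 858--892.

\bibitem{DF} M. del Pino and P. Felmer, Local mountain passes for semilinear elliptic problems in unbounded domains, Calc. Var. Partial Differential Equations 4 (1996), 121--137.

\bibitem{DKW} M. del Pino, M. Kowalczyk and J. Wei, Concentration on curves for nonlinear Schr\"odinger equations, Comm. Pure Appl. Math. 60 (2007), 113--146.

\bibitem{DFGX} Y. Deng, B. Feng, Q. Guo and H. Xie, Morse index, Leray--Schauder degree and local uniqueness for multi-peak concentrating solutions of a fractional Schr\"odinger equation, arXiv:2608.04380.

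\bibitem{DPV} E. Di Nezza, G. Palatucci and E. Valdinoci, Hitchhiker's guide to the fractional Sobolev spaces, Bull. Sci. Math. 136 (2012), 521--573.

\bibitem{FMV} M. M. Fall, F. Mahmoudi and E. Valdinoci, Ground states and concentration phenomena for the fractional Schr\"odinger equation, Nonlinearity 28 (2015), 1937--1961.

\bibitem{FQT} P. Felmer, A. Quaas and J. Tan, Positive solutions of the nonlinear Schr\"odinger equation with the fractional Laplacian, Proc. Roy. Soc. Edinburgh Sect. A 142 (2012), 1237--1262.

\bibitem{FW} A. Floer and A. Weinstein, Nonspreading wave packets for the cubic Schr\"odinger equation with a bounded potential, J. Funct. Anal. 69 (1986), 397--408.

\bibitem{FL} R. L. Frank and E. Lenzmann, Uniqueness of non-linear ground states for fractional Laplacians in $\R$, Acta Math. 210 (2013), 261--318.

\bibitem{FLS} R. L. Frank, E. Lenzmann and L. Silvestre, Uniqueness of radial solutions for the fractional Laplacian, Comm. Pure Appl. Math. 69 (2016), 1671--1726; numbering as in arXiv:1302.2652.

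\bibitem{Haj} P. Haj\l asz, Sobolev spaces on an arbitrary metric space, Potential Anal. 5 (1996), 403--415.

\bibitem{H} L. H\"ormander, The Analysis of Linear Partial Differential Operators III, Springer, 1985.

\bibitem{K} T. Kato, Perturbation Theory for Linear Operators, Springer, 1995.

\bibitem{Le} N. Q. Le, On the second inner variation of the Allen--Cahn functional and its applications, Indiana Univ. Math. J. 60 (2011), 1843--1856.

\bibitem{MMM} F. Mahmoudi, A. Malchiodi and M. Montenegro, Solutions to the nonlinear Schr\"odinger equation carrying momentum along a curve, Comm. Pure Appl. Math. 62 (2009), 1155--1264.

\bibitem{MMP} F. Mahmoudi, R. Mazzeo and F. Pacard, Constant mean curvature hypersurfaces condensing on a submanifold, Geom. Funct. Anal. 16 (2006), 924--958.

\bibitem{MSY} F. Mahmoudi, F. Subiabre S\'anchez and W. Yao, On the Ambrosetti--Malchiodi--Ni conjecture for general submanifolds, J. Differential Equations 258 (2015), 243--280.

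\bibitem{MM} A. Malchiodi and M. Montenegro, Multidimensional boundary layers for a singularly perturbed Neumann problem, Duke Math. J. 124 (2004), 105--143.

\bibitem{PPS} F. Pacard, F. Pacella and B. Sciunzi, Solutions of semilinear elliptic equations in tubes, J. Geom. Anal. 24 (2014), 445--471.

\bibitem{R} P. H. Rabinowitz, On a class of nonlinear Schr\"odinger equations, Z. Angew. Math. Phys. 43 (1992), 270--291.

\bibitem{Seok} J. Seok, Spike-layer solutions to nonlinear fractional Schr\"odinger equations with almost optimal nonlinearities, Electron. J. Differential Equations 2015, No. 196, 1--19.

\bibitem{WWY} L. Wang, J. Wei and J. Yang, On Ambrosetti--Malchiodi--Ni conjecture for general hypersurfaces, Comm. Partial Differential Equations 36 (2011), 2117--2161.

\end{thebibliography}
\end{document}
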